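\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\centerline{\large\bf THE LEAST NUMBER OF HAMILTONIAN FIXED POINTS}
\centerline{\large\bf ON HERMITIAN SYMMETRIC SPACES}

\vskip 0.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
{\small Let $M$ be a Hermitian symmetric space of compact type and of
complex dimension at least three, with its K\"ahler--Einstein form, and
let $N$ be the greatest common divisor of the genera of its irreducible
factors. Theorem \ref{main} states that the least number of fixed points
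of a smooth Hamiltonian diffeomorphism of $M$ is exactly $N$. This number
is $m$ for the Grassmannian $\Gr(k,m)$, and it is $1$ for
$\C P^1\times\C P^2$. The examples are obtained by fusing the fixed points
of an isometry inside the global Darboux chart given by the symplectic
duality of Di Scala and Loi. It follows that projective spaces are the
only such $M$ which satisfy the degenerate Arnold conjecture
(Theorem \ref{second}).

\vskip 0.3cm
\noindent{\it Subj.Class}: 53D05, 53D40, 32M15.}

\section{Introduction}

V.~I.~Arnold \cite[Appendix 9]{ar} conjectured that a Hamiltonian
diffeomorphism of a closed symplectic manifold has at least as many fixed
points as a smooth function must have critical points, with no
nondegeneracy assumption. In real dimension $2n$ this would give at least
$n+1$ fixed points. Fortune \cite{fo} proved the conjecture for $\C P^n$,
and Rudyak and Oprea \cite{ro} proved it when $\omega$ and $c_1$ vanish on
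$\pi_2$. Buhovsky, Humili\`ere and Seyfaddini \cite{bhs} showed that it
fails for Hamiltonian \emph{homeomorphisms}. Smooth counterexamples were
found in 2026 on the quadrics $Q^3$ and $Q^2$, with three and two fixed
points; they are quoted as [Ope26] and [Jia26] by Blakey and Krutowski
\cite{bk}. The latter authors treat the quadrics $Q^n$ with $n\geq5$ and
go below Arnold's bound on families of isotropic Grassmannians. They
expect, but leave open, an example with four fixed points on
$Q^4=\Gr(2,4)$. (See \cite{go} for related Lagrangian intersections.)

\vskip 0.3cm

\noindent These examples raise the problem of finding the true minimum. We
solve it for Hermitian symmetric spaces of compact type (HSSCT). Write such
a space as a product $M=M_1\times\cdots\times M_s$ of irreducible ones, and
let $g_i$ be the genus of $M_i$, which is also its Fano index. We give $M$
the invariant K\"ahler--Einstein form $\omega$ with $[\omega]=c_1(M)$. If
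$M$ is irreducible, every invariant K\"ahler form is a multiple of
$\omega$. The minimal Chern number of $M$ is
\[
N=\gcd(g_1,\dots,g_s).
\]

\begin{teor}\label{main}
Let $(M,\omega)$ be as above, of complex dimension $n\geq3$. Then:
\begin{itemize}
\item[(L)] $N$ is a \emph{lower bound}: every Hamiltonian diffeomorphism
of $M$ has at least $N$ fixed points;
\item[(E)] for every integer $k\geq N$ there \emph{exists} a $C^\infty$
Hamiltonian diffeomorphism of $M$ with exactly $k$ fixed points.
\end{itemize}
\end{teor}

\noindent For the irreducible spaces the minimum compares with the
conjectured bound as follows.
\[
\begin{array}{c|c|c}
M & n+1 & N\\ \hline
\Gr(k,m) & k(m-k)+1 & m\\
SO(2m)/U(m) & m(m-1)/2+1 & 2m-2\\
Sp(m)/U(m) & m(m+1)/2+1 & m+1\\
Q^n & n+1 & n\\
E_6/Spin(10)\cdot U(1) & 17 & 12\\
E_7/E_6\cdot U(1) & 28 & 18
\end{array}
\]
The first line contains the example expected in \cite{bk}. Among reducible
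spaces, the minimum is $2$ for $(\C P^1)^n$, and $\C P^1\times\C P^2$
carries a smooth Hamiltonian diffeomorphism with a \emph{single} fixed
point. The spaces with $n\leq2$ are $\C P^1$, $\C P^2$ and $Q^2$. For them
(L) holds with the same proof, and the value $N$ is attained by a generic
rotation or by the example on $Q^2$ recalled above.

\vskip 0.3cm

\noindent Statement (L) is in substance the quantum cup-length estimate of
Schwarz \cite{sc}, and we include its short derivation for completeness.
The new statement is (E). Its proof uses the result of Di Scala and
Loi \cite{dl} that the spectral calculus of a Jordan triple system produces
Darboux coordinates which are both global and equivariant. (In \cite{lmz}
these coordinates were used to compute capacities.) We use them in two
ways. Centered at a fixed point of an isometry, they make the isometry
linear. Centered at a generic point, they place all its fixed points in one
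convex domain of $\C^n$, whose complement in $M$ is a divisor. In this
domain there are two obstructions to fusing fixed points along an arc, an
action and a Maslov index. For a suitable isometry both are measured by the
argument of its Jacobian. Winding the arc around the poles of the Jacobian
changes this argument by multiples of $2\pi g_i$, and this is how $N$
appears.

The fusion of critical points of a function goes back to Takens \cite{ta}.
The idea of joining fixed points by a tree and collapsing it comes from
\cite{bhs}, where the result of the collapse is only continuous.

\vskip 0.3cm

\noindent Section \ref{basic} recalls the duality and constructs the
isometry. Section \ref{model} carries out the fusion for one explicit flow
on $\C^n$. In Section \ref{lower} we prove (L). In Section \ref{reduction}
we prove (E) by reduction to the explicit flow and deduce Theorem
\ref{second}. Two deformation lemmas are proved in the appendix.

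\section{Jordan triple systems, Hermitian spaces of compact type and their
isometries}\label{basic}

\subsection{HSSCT and Jordan triple systems}
The facts in this subsection are standard (see \cite{lo} and
\cite[Section 2]{dl}). Choose an origin $o\in M$. The tangent space
$V=V_1\oplus\cdots\oplus V_s$ at $o$ is a Hermitian positive Jordan triple
system, with operators $D(u,v)=\{u,v,\cdot\}$ and Bergman operator
$B(u,v)$. It is embedded in $M$ as a Zariski open set, with $0=o$. The
complement $Y_i=M_i\setminus V_i$ is an irreducible divisor, and the
constant holomorphic volume form of $V_i$ has a pole of order $g_i$ along
it. Put $P(z)=\det B(z,-z)$. This positive function attains its minimum
only at $0$, and on $V$
\begin{equation}\label{forms}
\omega=d\lambda,\qquad
\lambda=\frac{i}{4\pi}(\bar\partial-\partial)\log P,\qquad
\omega^n=\mathrm{const}\cdot P^{-1}\,\Theta\wedge\bar\Theta,
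\end{equation}
where $\Theta=dz_1\wedge\cdots\wedge dz_n$. The bounded symmetric domain
$\Omega\subset V$ dual to $M$ is convex.

\subsection{The duality charts}
Choose linear coordinates $z=q+ip$ on $V$ in which the flat form
$\omega_0=\frac{i}{2\pi}\partial\bar\partial\tr D(z,z)$ equals
$\sum dq_a\wedge dp_a$. Let $I_0(M)$ be the identity component of the
isometry group. It consists of Hamiltonian diffeomorphisms, since $M$ is
simply connected.

\begin{teor}[Di Scala--Loi {\cite[Theorem 1.1]{dl}}]\label{duality}
The map $\Psi(z)=B(z,z)^{-1/4}z$ is a diffeomorphism $\Omega\to V$ with
$\Psi^*\omega=\omega_0$. It commutes with the stabilizer of $o$ in
$I_0(M)$, which acts on $V$ by unitary linear maps.
\end{teor}

\noindent (On the factor $V_i$ both our forms are $g_i$ times those of
\cite{dl}.) Composing $\Psi$ with an element of $I_0(M)$ which takes $o$ to
$x$, we get a Darboux chart $\Psi_x:\Omega\to M$ centered at any given
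$x\in M$. Its differential at $0$ is unitary, and in this chart every
element of $I_0(M)$ fixing $x$ is a unitary linear map.

\subsection{The Jacobian of an isometry}
For $\varphi\in I_0(M)$ let $V'=V\cap\varphi^{-1}(V)$, and define the
holomorphic function $J:V'\to\C^*$ by $\varphi^*\Theta=J\Theta$.

\begin{lemma}\label{jacobian}
Suppose that on no factor $M_i$ does $\varphi$ fix the origin. Then:
\begin{itemize}
\item[(i)] $\varphi^*\lambda-\lambda=\frac1{2\pi}\,d\arg J$ on $V'$;
\item[(ii)] $J=j^N$ for a holomorphic function $j$ on $V'$, and any two
points with the same value of $j$ are joined by a path $c$ in $V'$ with
$\int_c d\arg J=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\varphi$ preserves $\omega^n$, (\ref{forms}) gives
$P\circ\varphi=|J|^2P$. This implies (i).

The same identity holds on each factor. If the $i$-th component of
$\varphi$ preserved $V_i$, its Jacobian would be a polynomial without
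zeros, hence a constant. That component would then fix the minimum point of
$P|_{V_i}$, contrary to the hypothesis. So the preimage of $Y_i$ meets
$V_i$ in the zero set of a nonconstant irreducible polynomial $f_i$. After
rescaling the $f_i$ we have $J=\prod f_i^{-g_i}$. Put
$j=\prod f_i^{-g_i/N}$.

The set $V'=\{f_1\cdots f_s\neq0\}$ is connected. Along a small loop around
a generic point of $\{f_i=0\}$, the function $j$ winds $-g_i/N$ times, and
these integers generate $\Z$. Along a path between two points with the same
value of $j$, the winding of $j$ is an integer. Inserting such loops makes
it zero.
\end{proof}

\subsection{A distinguished isometry}
The isometry below is Kostant's element of type $\rho$ (see \cite{ko}).

\begin{lemma}\label{principal}
There is $\varphi\in I_0(M)$ with finitely many fixed points, at each of
which the eigenvalues of the complex linear map $d\varphi$ are
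$e^{i\theta_1},\dots,e^{i\theta_n}$ with
\begin{equation}\label{angles}
0<\theta_a<2\pi,\qquad \theta_1+\cdots+\theta_n=n\pi .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $M$ is irreducible. Let $\mathfrak t$ be a Cartan
subalgebra of the Lie algebra of $I_0(M)$, with the inner product for which
long roots have squared length $2$. Let $\rho$ be half the sum of the
positive roots, and let $h=1+\langle\alpha_{\max},\rho\rangle$ be the dual
Coxeter number. Then $0<\langle\alpha,\rho\rangle<h$ for $\alpha>0$. The
formula for the Killing form reads
$\sum_\alpha\langle\alpha,\mu\rangle\alpha=2h\mu$ for $\mu\in\mathfrak t$,
the sum being over all roots.

The space $M$ is an adjoint orbit. At each point $\mu$ of the finite set
$M\cap\mathfrak t$ the roots take only the values $0,\pm1$, and the weights
of the holomorphic tangent space form the set
$R_\mu=\{\alpha:\langle\alpha,\mu\rangle=1\}$. Hence
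$\sum_{\alpha\in R_\mu}\alpha=h\mu$.

Let $\varphi$ be the element of the maximal torus which acts on the root
space of $\alpha$ by $\exp(2\pi i\langle\alpha,\rho\rangle/h)$. None of
these numbers is $1$, so $\Fix\varphi=M\cap\mathfrak t$. Suppose that
$R_\mu$ contains $n_+$ positive and $n_-$ negative roots. Then
$\langle\mu,\rho\rangle=(n_+-n_-)/2$. The angle belonging to
$\alpha\in R_\mu$ is $2\pi\langle\alpha,\rho\rangle/h$, increased by $2\pi$
if $\alpha<0$. The sum of the angles is therefore
$2\pi(\langle\mu,\rho\rangle+n_-)=n\pi$.
\end{proof}

\section{The fusion of fixed points for the model flow}\label{model}

The Hamiltonian vector field of a function $G$ on $\C^n$ is
$X_G=-i\nabla G$. On $\C^2$ write
\[
z_2\sin z_1=\ell+iH
\]
with $\ell$ and $H$ real. The Cauchy--Riemann equations give
$\nabla H=i\nabla\ell$. Therefore
\begin{equation}\label{lyap}
X_H=\nabla\ell,\qquad d\ell(X_G)=\langle\nabla H,\nabla G\rangle
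\quad\text{for every }G.
\end{equation}
The critical points of $H$ are the points of $\pi\Z\times\{0\}$.

Let $\Gamma$ be a union of $k_0\geq1$ disjoint compact intervals of the
$q_1$-axis with endpoints in $\pi\Z$. An interval may be a single point. We
call the points of $\Gamma\cap\pi\Z$ \emph{vertices}, and the segments of
$\Gamma$ between consecutive vertices \emph{edges}. Both $H$ and $\ell$
vanish on $\Gamma$.

\begin{lemma}\label{fusion}
Let $k\geq k_0$. Let $O\subset\C^2$ be a bounded open neighbourhood of
$\Gamma$ in which the only critical points of $H$ are the vertices. There
is a smooth function $G$ on $\C^2$ such that:
\begin{itemize}
\item[(i)] $G-H$ has compact support in $O$, and $|G-H|\leq2\sup_O|H|$;
\item[(ii)] $G$ has exactly $k$ critical points in $O$;
\item[(iii)] every $1$-periodic orbit of $X_G$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\nabla H|^2=|z_2\cos z_1|^2+|\sin z_1|^2$. If
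$|\sin z_1|^2<1/2$, then $|\cos z_1|^2>1/2$ and
$|\nabla H|^2\geq\sqrt2\,|z_2\sin z_1|$. Hence $|\nabla H|^2\geq|H|$ on the
slab $\{|H|<1/2\}$. The gradient line of $H$ from a point $z$ of the slab
towards the level $H=0$ thus has length at most $2|H(z)|^{1/2}$. Let $r(z)$
be its endpoint. The map $r$ is constant along gradient lines, and
\begin{equation}\label{retr}
|r(z)-z|\leq2|H(z)|^{1/2}.
\end{equation}
These two properties make $r$ continuous. It is smooth wherever $r(z)$ is
not a critical point.

Let $\kappa\in C_c^\infty(O,[0,1])$ equal $1$ near $\Gamma$. Since $\kappa$
is constant near each critical point of $H$, the function $\kappa\circ r$
is smooth. Let $\beta\in C_c^\infty((-\delta,\delta),[0,1])$ be even, equal
to $1$ near $0$, and nonincreasing on $[0,\infty)$. Set
\[
G_0=H\cdot\bigl(1-(\kappa\circ r)\,\beta(H)\bigr).
\]
By (\ref{retr}), $G_0-H$ has compact support in $O$ when $\delta$ is small.
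Moreover
\begin{equation}\label{three}
G_0=0\text{ near }\Gamma,\qquad |G_0|\leq|H|,\qquad
\langle\nabla H,\nabla G_0\rangle\geq0,
\end{equation}
because the last expression equals
$|\nabla H|^2\bigl(1-(\kappa\circ r)(\beta(H)+H\beta'(H))\bigr)$.

Let $U\subset O$ be an open neighbourhood of $\Gamma$ on which $G_0=0$. Let
$U_1\subset U$ be a union of $k_0$ disjoint closed solid ellipsoids whose
foci are the endpoints of the components of $\Gamma$. The confocal
ellipsoids identify each component of $U_1\setminus\Gamma$ with
$S^3\times(0,1]$. Hence there is a diffeomorphism $\sigma$ from the
complement in $\C^2$ of the $k_0$ centres onto $\C^2\setminus\Gamma$ which
is the identity outside $U_1$.

Repeating the construction of $G_0$, choose functions $G_m$, $m\geq1$,
which satisfy (\ref{three}) and equal $H$ outside $U_1$ and outside the
$1/m$-neighbourhood of $\Gamma$. Each $G_m\circ\sigma$ vanishes near the
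centres, so it extends smoothly across them. Choose $\epsilon_m>0$ with sum
$1$, decreasing so fast that
\[
G_\infty=\sum_{m\geq1}\epsilon_m\,G_m\circ\sigma
\]
converges in $C^\infty$. Then $G_\infty=H$ outside $U_1$, and the centres
are critical points of $G_\infty$. There are no others in $O$. Indeed, near
a point of $O\setminus\Gamma$ all but finitely many $G_m$ equal $H$, so by
(\ref{three}) the derivative of $\sum\epsilon_mG_m$ along $\nabla H$ is
positive there.

We now add $k-k_0$ critical points to $G_\infty$ inside $U_1$. Near a
regular point choose coordinates $(x,y)\in\R\times\R^3$ with
$G_\infty=\mathrm{const}+x$, and replace $x$ by $x(1-b(x)b(|y|))$. Here $b$
is an even bump function with small support, nonincreasing on $[0,\infty)$,
which takes its maximum $1$ only at $0$. This creates exactly one critical
point and does not enlarge the range of $G_\infty$ on $O$.

Finally put $G=(1-\eta)G_0+\eta G_\infty$ with $0<\eta<1$. Then (i) holds.
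We have $G=\eta G_\infty$ on $U$, and
$\langle\nabla H,\nabla G\rangle\geq\eta|\nabla H|^2$ outside $U_1$. This
gives (ii). By (\ref{lyap}), it also shows that a periodic orbit which
misses $U_1$ is constant. For small $\eta$, a $1$-periodic orbit $z(t)$
which meets $U_1$ stays in $U$, and there $|\ddot z|\leq|\dot z|$.
Wirtinger's inequality $2\pi\|\dot z\|_{L^2}\leq\|\ddot z\|_{L^2}$ then
gives $\dot z=0$.
\end{proof}

On $\C^n=\C^2\times\C^{n-2}$ let $\psi^t$ be the local flow of
\[
\widehat H(z,w)=H(z)+\tfrac\pi2|w|^2,
\]
and write $\psi=\psi^1$. We call it the \emph{model flow}. It preserves the
isotropic plane $\R^2\times\{0\}$, on which it is the complete flow
$\dot q_1=q_2\cos q_1$, $\dot q_2=\sin q_1$. Put
\[
\Delta=\bigcup_{0\leq t\leq1}\psi^t(\Gamma),\qquad
E=\Gamma\cup\psi(\Gamma).
\]
If $a\in\Gamma$ is not a vertex, then $\ell(\psi^ta)>0$ for all $t>0$. So
the orbit of $a$ never returns to $\Gamma$ and never meets a line
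$q_1\in\pi\Z$. It follows that
\begin{equation}\label{delta}
\Gamma\cap\psi(\Gamma)=\{\text{vertices}\},\qquad
\Delta\cap\psi^{-1}(\Delta)=\Gamma,\qquad
\Delta\subset\Gamma\times[-1,1].
\end{equation}
Each edge $e$ gives a loop $e\cup\psi(e)$ in $E$, which is contractible in
$\Delta$.

\begin{prop}\label{modelprop}
Let $k\geq k_0$, let $W_1$ be a neighbourhood of $\Gamma$ in $\C^n$, and
let $W'$ be a sufficiently small open neighbourhood of $\Delta$. There is a
Hamiltonian diffeomorphism $h$, generated by functions with compact support
in $W'$, such that the equation $h\psi(a)=a$ has exactly $k$ solutions with
$\psi(a)\in W'$. All of them lie in $W_1$.
\end{prop}

\begin{proof}
We take $W'$ so small that $\psi^t$ is defined on it for $|t|\leq1$, and
that the vertices are the only critical points of $\widehat H$ in it.
Choose $\epsilon>0$ and $O$ so small that $S=O\times\{|w|^2<\epsilon\}$
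lies in $W_1$ and $\psi^t(S)\subset W'$ for $0\leq t\leq1$. Let
$\zeta\in C_c^\infty((-\epsilon,\epsilon))$ equal $1$ near $0$. Shrink $O$
until $4\sup|\zeta'|\,\sup_O|H|<\pi$, take $G$ from Lemma \ref{fusion}, and
put
\[
\widehat G=\widehat H+\zeta(|w|^2)\,(G-H)(z).
\]
Along an orbit of $\widehat G$ the vector $w$ rotates with angular speed
$\pi+2\zeta'(|w|^2)(G-H)$, which lies in $(0,2\pi)$. So a $1$-periodic
orbit has $w=0$, and it is constant by Lemma \ref{fusion}. Exactly $k$ such
orbits lie in $W'$, and they all lie in $S$.

Let $h_t$, $0\leq t\leq1$, be generated by
$(\widehat G-\widehat H)\circ\psi^{t-1}$, which has compact support in
$W'$. Put $h=h_1$. If $\psi(a)\in W'$, then
$t\mapsto\psi^{t-1}h_t\psi(a)$ is the orbit of $\widehat G$ from $a$ to
$h\psi(a)\in W'$. The assertion follows.
\end{proof}

\section{Proof of (L)}\label{lower}

The manifold $M$ is monotone, and $\omega(\pi_2(M))=N\Z$. Consider its
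rational quantum homology, with Novikov variable $T$ of degree $-2N$. We
use the following properties of the spectral invariants $c(a,K)$ of a class
$a\neq0$ and a Hamiltonian $K$ (see \cite{sc}, and \cite[Sections 2 and
6]{gg}).
\begin{itemize}
\item[(a)] $c(a,K)$ is the action of a capped $1$-periodic orbit of $K$.
\item[(b)] If $T^m$ is the lowest power of $T$ in $a$, then
$|c(a,K)+mN|\leq C$, where $C$ depends only on $K$.
\item[(c)] If the $1$-periodic orbits are isolated, $u\in H_{<2n}(M)$ and
$u*a\neq0$, then $c(u*a,K)<c(a,K)$.
\end{itemize}
Let $u$ be the class of a Schubert divisor. The quantum product of two
Schubert classes has nonnegative coefficients and is never zero \cite{fw}.
Hence $u^d\neq0$ for all $d$. For degree reasons, each power $T^m$ in $u^d$
has $mN\leq d$.

Suppose that the time-one map of $K$ has $f<\infty$ fixed points. By (b)
and (c), the numbers $c(u^0,K),\dots,c(u^d,K)$ are distinct and lie in
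$[-d-C,C]$. By (a), they belong to at most $f$ cosets of $N\Z$. Thus
\[
d+1\leq f\Bigl(\frac{d+2C}{N}+1\Bigr).
\]
Letting $d\to\infty$ gives $f\geq N$. \qed

\section{Proof of (E) by reduction to the model flow}\label{reduction}

Let $\varphi$ be the isometry of Lemma \ref{principal}. Choose the origin
$o$ generically, so that $\Fix\varphi\subset V$ and Lemma \ref{jacobian}
applies. From now on we identify $(V,\omega)$ with the convex domain
$(\Omega,\omega_0)$ by means of $\Psi$. Differentials of symplectic maps
between open subsets of $\C^n$ and of $V$ thus become elements of
$\Sp=\Sp(2n,\R)$.

By (\ref{angles}), $J=(-1)^n$ at every fixed point. So $j$ takes $k_0\leq N$
values on $\Fix\varphi$. Choose $\Gamma$ with $k_0$ components and a
bijection $v\mapsto x_v$ from its vertices onto $\Fix\varphi$, such that
$j(x_v)$ is constant on each component. Near $v$ put
$\chi_v(z)=\Psi_{x_v}(z-v)$.

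\subsection{Normalization at the fixed points}
In the chart $\chi_v$ the map $\varphi$ is unitary. Moving its angles
$\theta_a$ linearly to $\pi$ gives a path $U_v$ of unitary matrices which
ends at $-I$. By (\ref{angles}), this path avoids the eigenvalue $1$ and
has \emph{constant determinant}.

The eigenvalues of $d\psi(0)$ are $e,e,e^{-1},e^{-1},-1,\dots,-1$, so
$\det(I-d\psi(0))>0$. The set $\{A\in\Sp:\det(I-A)>0\}$ is connected
\cite{cz}. Choose a path $C_0$ in it from $-I$ to $d\psi(0)$. The model
flow commutes with the map $(z_1,z_2,w)\mapsto(z_1+\pi,-z_2,w)$, whose
linear part we call $R$. Hence for $v=m\pi$ the path $C_v=R^mC_0R^{-m}$
joins $-I$ to $d\psi(v)$. We write $*$ for concatenation of paths and a bar
for reversal.

Apply Lemma \ref{local} of the appendix, in disjoint small balls of $V$
around the points $x_v$, to the paths $U_v*C_v$. We get a Hamiltonian
isotopy $\varphi_\tau=k_\tau\circ\varphi$, $0\leq\tau\leq1$, such that
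\begin{equation}\label{normal}
\Fix\varphi_1=\Fix\varphi,\qquad
\varphi_1\chi_v=\chi_v\psi\ \text{ near each }v .
\end{equation}

\subsection{Joining the fixed points}
By Lemma \ref{jacobian} there is a smooth map $c:\Gamma\to V'$, equal to
$\chi_v$ near each $v$, with
\begin{equation}\label{zero}
\int_{c(e)}d\arg J=0\quad\text{for every edge }e.
\end{equation}
After a small generic perturbation away from the vertices, $c$ is an
embedding, and $\varphi_1c(a)=c(b)$ only when $a=b$ is a vertex. Indeed,
for $a$ and $b$ near vertices this follows from (\ref{normal}) and
(\ref{delta}). For $a=b$ it holds because $c(a)$ is not a fixed point. In
the remaining cases it is general position for curves in dimension $2n$.

Choose symplectic frames along $c$ whose first vector is $c'$ and which
equal $d\chi_v$ near each $v$. This is possible because the stabilizer of a
nonzero vector in $\Sp$ is connected. By Moser's argument, $c$ extends to a
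symplectic embedding $\iota$ of a neighbourhood of $\Gamma$, equal to
$\chi_v$ near each $v$. Near $\psi(\Gamma)$ define $\iota$ to be
$\varphi_1\iota\psi^{-1}$. The two definitions agree near the vertices by
(\ref{normal}), and the result is injective on $E$. So $\iota$ embeds a
neighbourhood of $E$ symplectically in $\Omega$, and
\begin{equation}\label{conj}
\varphi_1\iota=\iota\psi\quad\text{near }\Gamma .
\end{equation}

\begin{lemma}\label{obstructions}
For every edge $e$, the integral of $\iota^*\lambda$ along the loop
$e\cup\psi(e)$ vanishes, and $d\iota$ is contractible in $\Sp$ along this
loop.
\end{lemma}

\begin{proof}
Up to sign, the integral is $\int_{c(e)}(\varphi_1^*\lambda-\lambda)$. With
$\varphi$ in place of $\varphi_1$, it vanishes by Lemma \ref{jacobian} and
(\ref{zero}). The functions generating $k_\tau$ vanish at the points $x_v$
together with their differentials. Hence $k_1^*\lambda-\lambda$ has a
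primitive which vanishes at all the $x_v$. The first assertion follows.

Let $v,v'$ be the ends of $e$, and for $a\in e$ put
\[
F(a)=d\iota(a),\qquad
L_\tau(a)=F(a)^{-1}\,d\varphi_\tau(c(a))\,F(a).
\]
By (\ref{conj}), $d\iota(\psi a)=F(a)L_1(a)\,d\psi(a)^{-1}$. So we must
show that $L_1\simeq d\psi|_e$, where $\simeq$ denotes homotopy with fixed
endpoints.

Let $Z:\Omega\to\Sp$ be the unitary frame field of $M$ obtained by applying
the Gram--Schmidt process to the holomorphic coordinate frame of $V$. Then
$d\varphi(x)=Z(\varphi x)\,u(x)\,Z(x)^{-1}$, where $u(x)$ is unitary and
$\det u=J/|J|$. Since $\Omega$ is convex, $\varphi c|_e\simeq c|_e$.
Therefore
\[
L_0\simeq Q\,(u\circ c)\,Q^{-1},\qquad Q=F^{-1}(Z\circ c).
\]
The endpoints of $Q$ are unitary, so $Q$ is homotopic to a unitary path.
Thus $L_0$ is homotopic to a unitary path with determinant
$(J/|J|)\circ c$. The paths $U_v$ and $U_{v'}$ have constant determinant.
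By (\ref{zero}), the loop $\overline{U_v}*L_0*U_{v'}$ is therefore
contractible.

As $\tau$ varies, the endpoints of $L_\tau$ run along $U_v*C_v$ and
$U_{v'}*C_{v'}$. It follows that
\[
L_1\simeq\overline{C_v}*C_{v'} .
\]
Similarly, the homotopy $d\psi^t|_e$ gives
$d\psi|_e\simeq\overline{S_v}*S_{v'}$, where $S_v(t)=d\psi^t(v)$. The paths
$C_v*\overline{S_v}$ and $C_{v'}*\overline{S_{v'}}$ both go from $-I$ to
$I$, and they are conjugate by $R$. They are homotopic, because $\Sp$ is
connected and $\pm I$ are central. Hence $L_1\simeq d\psi|_e$.
\end{proof}

By Lemma \ref{obstructions} and Lemma \ref{extension} of the appendix, we
may assume that $\iota$ is a symplectic embedding of a neighbourhood $W$ of
the whole of $\Delta$. It still satisfies (\ref{conj}).

\subsection{Conclusion of the proof}
If $a\in\Delta\setminus\Gamma$ is close to $\Gamma$, then
$\varphi_1\iota(a)=\iota\psi(a)\notin\iota(\Delta)$ by (\ref{delta}). So
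the points $a\in\Delta\setminus\Gamma$ with
$\varphi_1\iota(a)\in\iota(\Delta)$ form a compact set $A$. Choose finitely
many Hamiltonians which vanish near $\iota(\Gamma)$ and whose vector fields
span $TM$ along $\iota(A)$. Let $\varphi_2$ be $\varphi_1$ preceded by
their flows, for small generic times. The set $\Delta$ lies in a plane, and
$2+2<2n$. By parametric transversality,
\begin{equation}\label{disjoint}
\{a\in\Delta:\varphi_2\iota(a)\in\iota(\Delta)\}=\Gamma .
\end{equation}
The perturbation is small and is supported away from $\iota(\Gamma)$, which
contains $\Fix\varphi_1$. Hence $\Fix\varphi_2=\Fix\varphi_1$, and
$\varphi_2\iota=\iota\psi$ on an open neighbourhood $W_1\subset W$ of
$\Gamma$.

By (\ref{disjoint}) and compactness, every sufficiently small neighbourhood
$W'\subset W$ of $\Delta$ has the following property:
\begin{equation}\label{small}
a\in W'\ \text{ and }\ \varphi_2\iota(a)\in\iota(W')
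\quad\Longrightarrow\quad a\in W_1 .
\end{equation}
Given $k\geq N\geq k_0$, take $h$ from Proposition \ref{modelprop}. Extend
$\iota h\iota^{-1}$ to $M$ by the identity, and set
\[
\Phi=(\iota h\iota^{-1})\circ\varphi_2 .
\]
This is a smooth Hamiltonian diffeomorphism of $M$.

Let $\Phi(x)=x$. If $\varphi_2(x)\notin\iota(W')$, then $x$ is a fixed
point of $\varphi_2$ outside $\iota(W')$, which is impossible. So
$\varphi_2(x)\in\iota(W')$, and hence $x=\iota(a)$ with $a\in W'$. By
(\ref{small}), $a\in W_1$. Therefore $\psi(a)\in W'$ and $h\psi(a)=a$.
Conversely, each of the $k$ solutions in Proposition \ref{modelprop} lies
in $W_1$, and so gives a fixed point of $\Phi$. Thus $\Phi$ has exactly $k$
fixed points. \qed

\vskip 0.3cm

\noindent Theorem \ref{main} yields a characterization of projective space.

\begin{teor}\label{second}
Let $M$ be a HSSCT of complex dimension $n\geq3$ with its
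K\"ahler--Einstein form. The degenerate Arnold conjecture holds for $M$ if
and only if $M=\C P^n$.
\end{teor}

\begin{proof}
Since $[\omega]^n\neq0$, every smooth function on $M$ has at least $n+1$
critical points. For $\C P^n$ this number is attained, and it equals $N$.
For every other irreducible space, the table in the introduction gives
$N\leq n$. For a reducible space, $N\leq g_1\leq\dim_\C M_1+1\leq n$.
\end{proof}

\section{Appendix: two technical results on symplectic germs}

\begin{lemma}\label{local}
Let $A(\tau)$, $0\leq\tau\leq1$, be a piecewise smooth path in $\Sp$ which
avoids the eigenvalue $1$. Let $g$ be a symplectic germ at $0\in\C^n$ with
$g(0)=0$ and $dg(0)=A(1)$. Then there is a Hamiltonian isotopy $k_\tau$,
generated by functions which are $O(|z|^2)$ and are supported in any
prescribed ball around $0$, such that:
\begin{itemize}
\item[(i)] $k_1A(0)$ equals $g$ near $0$, and $0$ is its only fixed point;
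\item[(ii)] $dk_\tau(0)A(0)$ is a reparametrization of the path $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Follow the linear maps $A(\tau)$ by the germs $g(tz)/t$, $0\leq t\leq1$.
After reparametrization this is a smooth path of germs $g_\tau$ from $A(0)$
to $g$, generated by functions $K_\tau=O(|z|^2)$. On a fixed ball we have
$|g_\tau(z)-z|\geq\delta|z|$ and $|g_\tau(z)|\leq C|z|$, with $\delta>0$.
Let $\beta$ be a bump function equal to $1$ near $0$. After enlarging $C$,
the vector field of $\beta(|z|/r)K_\tau$ is bounded by $C|z|$ for all small
$r$. In time $\epsilon$ its flow moves $z$ by at most
$(e^{C\epsilon}-1)|z|$.

Divide $[0,1]$ into intervals of length $\epsilon$, where
$C(e^{C\epsilon}-1)<\delta$. Suppose that, at the start $\tau_0$ of an
interval, the map constructed so far fixes only $0$ and equals $g_{\tau_0}$
near $0$. On this interval use the Hamiltonian $\beta(|z|/r)K_\tau$, with
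$r$ so small that the map equals $g_{\tau_0}$ on the preimage of the
support. By the above estimates no fixed point is created. Near $0$ the new
maps equal $g_\tau$. Induction over the intervals proves the lemma.
\end{proof}

The second result is an elementary case of Gromov's $h$-principle for
subcritical isotropic embeddings \cite{gr}. We keep the notation of Section
\ref{model}, and $\lambda$ denotes any primitive of $\omega_0$ on $\Omega$.

\begin{lemma}\label{extension}
Let $\iota$ be a symplectic embedding of a neighbourhood of $E$ into
$\Omega$. Suppose that, along each loop $e\cup\psi(e)$, the integral of
$\iota^*\lambda$ vanishes and $d\iota$ is contractible in $\Sp$. Then some
symplectic embedding of a neighbourhood of $\Delta$ into $\Omega$ agrees
with $\iota$ near $E$.
\end{lemma}

\begin{proof}
Take a diffeomorphism of the $q_2$-line which is the identity near $0$ and
maps $[-1,1]$ into a very small interval. By (\ref{delta}), its cotangent
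lift, extended by the identity in the other variables, maps $\Delta$ into
the domain of $\iota$. Composing with $\iota$, we get a symplectic
embedding $\iota'$ of a neighbourhood of $\Delta$ which equals $\iota$ near
$\Gamma$. Any symplectic embedding of a neighbourhood of $\Delta$ satisfies
the two hypotheses of the lemma, because the loops are contractible in the
isotropic set $\Delta$.

We correct $\iota'$ along the arcs $\psi(e)$, one at a time. Suppose that
$\iota'=\iota$ near the union $E_0$ of $\Gamma$ and the arcs already
treated, and let $\gamma$ be the next arc. We shall compose $\iota'$ with
compactly supported Hamiltonian diffeomorphisms of $\Omega$ which are the
identity near $\iota(E_0)$.

\emph{The arc.} The arcs $c_0=\iota'|_\gamma$ and $c_1=\iota|_\gamma$ agree
near their ends, and $\lambda$ has the same integral over both. A generic
perturbation of the linear homotopy joins them by embedded arcs $c_\tau$ in
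$\Omega$ which are fixed near the ends and meet $\iota(E_0)$ only at the
ends. We take $c_\tau$ stationary near $\tau=0$ and $\tau=1$. Then
$f(\tau)=\int_{c_\tau}\lambda-\int_{c_0}\lambda$ has compact support in
$(0,1)$.

Choose a short piece of the fixed part, and a small Darboux chart in which
this piece is the $q_1$-axis. We may assume that the chart meets neither
$\iota(E_0)$ nor the rest of any $c_\tau$. Replace the piece by the coil
\[
z_1=q_1,\qquad
z_2=\nu^{-1/2}\sum_\pm r_\pm(\tau)\,\beta_\pm(q_1)\,e^{\pm i\nu q_1},
\qquad z_3=\cdots=z_n=0 .
\]
Here $\beta_\pm$ are bump functions with disjoint supports and
$\int\beta_\pm^2=2$, and $r_\pm=(b\mp f)/2$, where
$b\in C_c^\infty((0,1))$ equals $1$ on the support of $f$. For large $\nu$
the coil stays in the chart. It changes the integral of $\lambda$ by
$r_+^2-r_-^2=-f$, and it leaves $c_0$ and $c_1$ unchanged.

Now $\int_{c_\tau}\lambda$ is constant. So the restriction of
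$\omega_0(\partial_\tau c_\tau,\cdot)$ to $c_\tau$ has a primitive which
vanishes near both ends. Extend this primitive to a compactly supported
function which vanishes near $\iota(E_0)$ and whose differential along
$c_\tau$ is $\omega_0(\partial_\tau c_\tau,\cdot)$. The resulting
Hamiltonian isotopy carries $c_0$ to $c_1$. We may therefore assume that
$\iota'=\iota$ on $\gamma$.

\emph{The germ.} The symplectic germ $g=\iota^{-1}\iota'$ fixes $\gamma$
pointwise and is the identity near its ends. By the hypothesis on $d\iota$
and $d\iota'$, the loop $dg|_\gamma$ is contractible in $\Sp$. Choose
Darboux coordinates $(q_1,y)$ in which $\gamma$ is a segment of $\{y=0\}$.
The loop then lies in the stabilizer of $\partial/\partial q_1$. It is
contractible there too, because $\pi_2(\R^{2n}\setminus0)=0$. Let
$A_\tau(q_1)$ be a homotopy in the stabilizer from $I$ to $dg|_\gamma$,
equal to $I$ near the ends. The germs
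\[
g_\tau(q_1,y)=(q_1,0)+A_\tau(q_1)(0,y)
+\tau\bigl(g(q_1,y)-(q_1,0)-A_1(q_1)(0,y)\bigr)
\]
join the identity to $g$, and their differentials along $\gamma$ are
symplectic. Moser's argument, with the radial primitive in $y$, makes them
symplectic. It does not change them on $\gamma$, near the ends, or for
$\tau=0,1$.

The vector field generating the path $\iota g_\tau^{-1}\iota^{-1}$ vanishes
along $\iota(\gamma)$ and near its ends. So it has a Hamiltonian which
vanishes there as well. Cut this Hamiltonian off outside a small
neighbourhood of $\iota(\gamma)$. Its time-one map is then the identity near
$\iota(E_0)$ and carries $\iota'$ to $\iota$ near $\gamma$. This completes
the inductive step.
\end{proof}

\end{document}
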